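\documentclass[12pt]{amsart}
\usepackage{amssymb}
\def\RR{\mathbb{R}}
\def\Sn{\mathbb{S}^n}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Type I ancient Yamabe flows]{Type I ancient solutions of the Yamabe flow: limit sets and loss of rotational symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The type I ancient Yamabe flows on $\Sn$ found by King and by Daskalopoulos, del Pino, King and Sesum are rotationally symmetric. We show that this symmetry fails for general type I flows, in every dimension $n\ge3$. First, by a reflection argument started at $t=-\infty$, we attach to each non-round type I flow a limit set of Assouad dimension less than $(n-2)/2$. The flow is rotationally symmetric exactly when this set has two points. We then prove that a complete conformal metric of scalar curvature one on a domain of $\Sn$ is the backward limit of a type I flow on $\Sn$ if and only if its curvature is bounded. In particular, there are type I flows without any symmetry, and limit sets of every dimension in $[0,(n-2)/2)$ occur.
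\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

On a closed manifold of dimension $n\ge3$, Hamilton's Yamabe flow deforms a metric inside its conformal class by
\begin{equation}\label{flow}
\partial_t g=-R_{g}\,g,
\end{equation}
with $R_g$ the scalar curvature. Its forward behaviour is well understood, see \cite{Ch,Ye,Br1,Br2}. We study its backward behaviour in the conformal class of the round sphere $(\Sn,g_0)$.

\subsection{Ancient flows}
A solution $g(t)=u^{4/(n-2)}g_0$ of \eqref{flow} on $\Sn\times(-\infty,T)$ is called {\sl ancient}. It is of {\sl type I} if
$$
\limsup_{t\to-\infty}\ |t|\max_{\Sn}|{\rm Rm}_{g(t)}|<\infty,
$$
and of type II otherwise. A {\sl symmetry} of the flow is a M\"obius map that preserves every $g(t)$. The flow is {\sl rotationally symmetric} if its symmetries contain a conjugate of $O(n)$.

On $\mathbb S^2$ the only ancient solutions are the round spheres and the King--Rosenau solutions \cite{DHS}. For $n\ge3$, King's solutions \cite{Ki} are of type I. Daskalopoulos, del Pino and Sesum \cite{DDS} built towers of bubbles, which are of type II. Daskalopoulos, del Pino, King and Sesum \cite{DDKS1,DDKS2} then took up the classification of type I solutions, and found new ones by merging two solitons along a cylinder. All these flows are rotationally symmetric. Recently Chen, Kim and Musso \cite{CKM} broke the symmetry with configurations of finitely many bubbles, which are again of type II.

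To our knowledge, the following problem has remained open: {\sl decide whether a type I ancient flow on $\Sn$ must be rotationally symmetric, and find the metrics that arise as the limit of $g(t)/|t|$ when $t\to-\infty$.}

\subsection{The symmetry problem and results}
The Assouad dimension $\dim_A\Lambda$ is the infimum of the $s$ such that the part of $\Lambda$ in any ball of radius $r$ can be covered by $C(r/\rho)^s$ balls of any radius $\rho<r$. It is not smaller than the Hausdorff dimension. For a closed set $\Lambda\subset\Sn$ we always write
$$
\Omega=\Sn\setminus\Lambda,\qquad d={\rm dist}(\cdot,\Lambda).
$$

\begin{theorem}\label{structure}
Let $n\ge 3$ and let $g(t)=u^{4/(n-2)}g_0$ be a type I ancient flow on $\Sn$ which is not a family of round spheres. There is a closed set $\Lambda$ with at least two points, the {\sl limit set} of the flow, with the following properties.
\begin{enumerate}
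\item As $t\to-\infty$, the conformal factor of $g(t)/|t|$ tends to $+\infty$ on $\Lambda$. On $\Omega$ these metrics subconverge in $C^\infty_{loc}$, and all their limits lie between $C^{-1}d^{-2}g_0$ and $Cd^{-2}g_0$.
\item At all times $|\nabla u|/u\le C_n/d$ on $\Omega$. The inversion in any hypersphere containing $\Lambda$ is a symmetry.
\item $\dim_A\Lambda<(n-2)/2$.
\item The flow is rotationally symmetric if and only if $\Lambda$ has exactly two points.
\end{enumerate}
\end{theorem}

If $g(t)/|t|$ converges, its limit is therefore complete. It is stationary for the rescaled flow, so it has scalar curvature one. Our main result says exactly which such metrics occur.

\begin{theorem}\label{existence}
Let $n\ge3$, let $\Omega\subsetneq\Sn$ be a domain, and let $g_\infty$ be a complete conformal metric on $\Omega$ with $R_{g_\infty}=1$. There is a type I ancient flow on $\Sn$ with
$$
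\lim_{t\to-\infty}g(t)/|t|=g_\infty\quad\text{in }C^\infty_{loc}(\Omega)
$$
if and only if $g_\infty$ has bounded curvature. The limit set of such a flow is $\Sn\setminus\Omega$.
\end{theorem}

\begin{corollary}\label{examples}
The following holds for every $n\ge3$.
\begin{enumerate}
\item Each finite set with at least two points is the limit set of a type I ancient flow. There are type I ancient flows whose only symmetry is the identity.
\item Let $M^n$ be closed and locally conformally flat, with scalar curvature one and infinite fundamental group. Its universal cover is the backward limit of a type I ancient flow on $\Sn$.
\item A number $\delta$ is the Hausdorff (or Assouad) dimension of the limit set of a type I ancient flow if and only if $0\le\delta<(n-2)/2$.
\end{enumerate}
\end{corollary}

We add three comments.

\noindent (i) No sign is imposed on the Ricci or the sectional curvature.

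\noindent (ii) Part (3) of Theorem \ref{structure} is a parabolic counterpart of the dimension bound of Schoen and Yau \cite{SY} for complete metrics of nonnegative scalar curvature.

\noindent (iii) We do not claim that $g(t)/|t|$ converges for every type I flow, nor that the flow in Theorem \ref{existence} is unique. We also do not know whether every closed set with at least two points and $\dim_A\Lambda<(n-2)/2$ is a limit set.

\subsection{Formulation as a fast diffusion}
Put
$$
\alpha=\frac{n-2}2,\qquad p=\frac{n+2}{n-2},\qquad L=-\Delta_{g_0}+\frac{n(n-2)}4 ,
$$
so that $\alpha p=\alpha+2=n-\alpha$. For $t<0$ write
$$
g(t)=\frac{4(n-1)}{n-2}\,|t|\,v^{\frac4{n-2}}g_0,\qquad \tau=-\frac{n+2}4\log|t| .
$$
Then $|t|R=v^{-p}Lv$, and \eqref{flow} becomes
\begin{equation}\label{fde}
\partial_\tau v^p=v^p-Lv .
\end{equation}
The flow is of type I when $v^{4/(n-2)}g_0$ has bounded curvature as $\tau\to-\infty$. The metric $g_\infty$ corresponds to a solution of $LV=V^p$ on $\Omega$.

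Our starting point is the method of Daskalopoulos, Sire and V\'azquez \cite{DSV} for the fractional Yamabe flow, which follows Ye \cite{Ye}. They lift a flow to a domain of $\Sn$ on whose boundary the conformal factor is infinite, and they bound $|\nabla u|/u$ by reflection. Our flows are smooth on the whole sphere, and the singular set appears only at $t=-\infty$. In Section \ref{sec:limit} we start the reflection there. This gives Theorem \ref{structure}, and also the information on $\Omega$ needed for Theorem \ref{existence}.

The flows of Theorem \ref{existence} leave $V$ along a positive eigenfunction $\varphi$ of the linearized equation. They are trapped between barriers of the kind used for the KPP equation \cite{HN}; the analogy with that equation was pointed out in \cite{DDKS1}. We apply the barriers to the potential $L^{-1}v^p$, as in the dual approach to nonlinear diffusion \cite{Pi,BV}. The barriers require $\varphi$ to grow slowly, while the type I bound requires it to grow at a definite rate towards every point of $\Lambda$. We obtain such a function in Section \ref{sec:eigen}, from Ancona's inequalities \cite{An} and a weighted form of the construction of doubling measures by Vol'berg and Konyagin \cite{VK}.

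\section{Conformal metrics and Green functions}

Distances $|x-y|$ and balls $B(x,r)$ on $\Sn$ are chordal. We write $a\lesssim b$ for $a\le Cb$, and $a\approx b$ for $a\lesssim b\lesssim a$.

\subsection{The flow on the sphere}
The operator $L$ obeys the maximum principle, and $L^{-1}$ has the kernel $c_n|x-y|^{2-n}$. Equation \eqref{fde} is M\"obius invariant and obeys the comparison principle. A solution that lies between two positive constants satisfies interior estimates of all orders.

By \cite{Ye}, the volume normalized flow on a closed locally conformally flat manifold converges smoothly to a metric of constant scalar curvature. In particular, a solution of \eqref{flow} on $\Sn$ exists until $u$ tends uniformly to zero.

Since $\partial_tR=(n-1)\Delta_gR+R^2$, a flow that starts at $t_0$ has $R\ge-1/(t-t_0)$. Thus a solution of \eqref{fde} on $\Sn$ that starts at $\tau_0$ satisfies
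\begin{equation}\label{onesided}
Lv\ge-C_nv^p,\qquad \partial_\tau v\le C_nv\qquad\text{for }\tau\ge\tau_0+1,
\end{equation}
and an ancient solution satisfies $Lv\ge0$. By H\"older's inequality, $\frac{d}{d\tau}\int v^p\ge\int v^p-C_n(\int v^p)^{1/p}$. Hence an ancient solution also satisfies
\begin{equation}\label{mass}
\limsup_{\tau\to-\infty}\int_{\Sn}v^p<\infty .
\end{equation}

\subsection{Complete metrics of bounded curvature}
The next estimate is due to Schoen and Yau \cite{SY}. We recall the proof.

\begin{lemma}\label{lower}
Let $LV=V^p$ on a domain $\Omega\subsetneq\Sn$, and let $h=V^{4/(n-2)}g_0$ be complete with bounded curvature. Then $V\gtrsim d^{-\alpha}$.
\end{lemma}

\begin{proof}
Project stereographically from a point of $\Omega$ and write $h=\hat V^{4/(n-2)}|dx|^2$. By conformal covariance, $\Delta_h\hat V^{-1}=\hat V^{-1}$. The gradient estimate of \cite{CY} bounds $|\nabla\log\hat V|_h=\alpha|\nabla\hat V^{-1/\alpha}|$ near $\partial\Omega$. Along a segment to a nearest boundary point, $\hat V^{-1/\alpha}$ is therefore uniformly Lipschitz. It tends to zero because $h$ is complete.
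\end{proof}

\subsection{Green functions on hyperbolic manifolds}
We use the following theorem of Ancona \cite[Chapter V]{An}.

\begin{theorem}[Ancona's inequalities]\label{ancona}
Let $X$ be a complete Gromov hyperbolic Riemannian manifold whose balls of some fixed radius are uniformly bi-Lipschitz to Euclidean balls. Let $\sigma>0$, and let $G_\sigma$ be the minimal Green function of $\sigma-\Delta$. If $y$ lies on a minimizing geodesic from $x$ to $z$, at distance at least one from both, then
$$
G_\sigma(x,z)\approx G_\sigma(x,y)\,G_\sigma(y,z),
$$
with constants that depend only on $X$ and $\sigma$.
\end{theorem}

Put $G=\min(G_\sigma,1)$. Then $G\approx G_\sigma$ for points at distance at least one. By Harnack's inequality, $G$ changes by a bounded factor when one of its arguments moves a bounded distance. Quasi-geodesics stay close to geodesics, so the conclusion holds for $G$ and any three points taken in order on a quasi-geodesic with given constants. The inequality $G(x,z)\gtrsim G(x,y)G(y,z)$ holds for all triples, by Harnack's inequality and the maximum principle.

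\section{The limit set of a general type I flow}\label{sec:limit}

We treat two situations together.
\begin{itemize}
\item[(F)] $v$ is an ancient solution of \eqref{fde} on $\Sn$ and $\tau_k\to-\infty$. The functions $v^{-1/\alpha}(\cdot,\tau_k+\cdot)$ converge locally uniformly on $\Sn\times\RR$ to a function $v_\infty^{-1/\alpha}$ whose zero set is $\Lambda\times\RR$.
\item[(S)] $v=v_\infty=V$ is a stationary solution on $\Omega=\Sn\setminus\Lambda$.
\end{itemize}
In case (F), the set $\Omega$ is nonempty by \eqref{mass}, and the convergence is smooth on $\Omega\times\RR$. In the three lemmas below we assume
\begin{equation}\label{standing}
\Lambda\neq\emptyset,\qquad v_\infty\gtrsim d^{-\alpha}\quad\text{on }\Omega\times\RR .
\end{equation}

\noindent{\sc Reflection from $\tau=-\infty$.}
For an open round ball $B$, let $I_B$ be the inversion in $\partial B$ and put $v^B=|I_B'|^\alpha\,v\circ I_B$. We call $B$ {\sl admissible} if $v\ge v^B$ outside $B$ at all times. In case (S) the next lemma goes back to Schoen \cite{Sc2}. We use moving spheres in the form of \cite{LZ}.

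\begin{lemma}\label{reflection}
Every ball $B\subset\Omega$ is admissible.
\end{lemma}

\begin{proof}
Admissibility passes to limits of balls, so we may assume $\overline B\subset\Omega$. Call such a ball {\sl strict} if, at $\tau=0$, the function $v_\infty-v_\infty^B$ is positive on $\Omega\setminus\overline B$ and has positive outer normal derivative on $\partial B$. Near $\Lambda$ the function $v_\infty$ is large and $v_\infty^B$ is bounded. Hence strictness is an open condition on $B$.

A strict ball is admissible. This is clear in case (S). In case (F), the convergence gives $v\ge v^B$ outside $B$ at time $\tau_k$ for all large $k$. The comparison principle keeps this inequality at later times, and $\tau_k\to-\infty$.

Conversely, an admissible ball with $\overline B\subset\Omega$ is strict. Indeed, $v_\infty-v_\infty^B\ge0$ solves a linear parabolic equation on $(\Omega\setminus\overline B)\times\RR$. Every component of $\Omega\setminus\overline B$ accumulates at $\Lambda$, where this function tends to infinity. The strong maximum principle and Hopf's lemma now apply.

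Finally, take stereographic coordinates in which $B$ is centred at $0$, and let $\hat v$ be the Euclidean conformal factor of $v_\infty(\cdot,0)$. For some $r_0>0$, the function $|x|^\alpha\hat v$ has positive radial derivative on $0<|x|\le r_0$. Also $\hat v\ge c|x|^{2-n}$ for $|x|\ge r_0$. These two facts show that $\{|x|<\lambda\}$ is strict for small $\lambda$. The radii for which this ball is admissible thus form a nonempty, open and closed subset of $(0,{\rm radius}(B)]$.
\end{proof}

\noindent{\sc Gradient estimate and size of the singular set.}

\begin{lemma}\label{gradient}
On $\Omega$ we have $|\nabla v|/v\le C_n/d$ and $v_\infty\le C_nd^{-\alpha}$.
\end{lemma}

\begin{proof}
Given $x\in\Omega$, project from the antipode of $x$, and let $\hat v$ be the Euclidean conformal factor of $v$. For each unit vector $e$, the Euclidean ball of radius $\lambda=c_nd(x)$ with outer normal $e$ at $x$ is admissible. Differentiating $v\ge v^B$ at $x$ gives $\partial_e\log\hat v\ge-\alpha/\lambda$. This is the gradient bound. It passes to $v_\infty$, and gives a Harnack inequality on $B(x,d(x)/2)$.

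For the upper bound we use a local mass estimate, as in \cite{HP}. Write $d=d(x)$. Take a cutoff $\zeta$ supported in $B(x,d/2)$ and equal to one on $B(x,d/4)$, with $|L\zeta|\lesssim d^{-2}$. Then $m(\tau)=\int v_\infty^p\zeta\approx d^nv_\infty^p(x,\tau)$ satisfies
$$
m'\ge m-C_nd^{n-2}(d^{-n}m)^{1/p}.
$$
It is bounded on $\RR$, by \eqref{mass} in case (F). If the right-hand side were positive at some time, $m$ would tend to infinity. So it is never positive, and $v_\infty^{p-1}\le C_nd^{-2}$.
\end{proof}

\begin{lemma}\label{dimension}
We have $\dim_A\Lambda<\alpha$ and $\int_\Omega d^{-\alpha-2}<\infty$. For $\xi\in\Lambda$ and $r\le10$, the ball $B(\xi,r)$ contains a point with $d\gtrsim r$.
\end{lemma}

\begin{proof}
Since $v_\infty\approx d^{-\alpha}$, for a large fixed $T$ the function $\bar v=\int_0^Tv_\infty\,d\tau$ satisfies
$$
L\bar v=\int_0^Tv_\infty^p\,d\tau-v_\infty^p(T)+v_\infty^p(0)\ge d^{-\alpha-2}\quad\text{on }\Omega .
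$$
It tends to infinity at $\partial\Omega$. The maximum principle, applied with truncations of the right-hand side, gives
\begin{equation}\label{aikawa}
\int_\Omega|x-y|^{2-n}d(y)^{-\alpha-2}\,dy\lesssim d(x)^{-\alpha},\qquad x\in\Omega .
\end{equation}
In particular $d^{-\alpha-2}$ is integrable on $\Omega$. Therefore the gradient of $\min(1,d/\epsilon)$ tends to zero in $L^1(\Sn)$ as $\epsilon\to0$, and $\Lambda$ has measure zero.

Let $\delta$ be the supremum of $d$ on $B(\xi,r)$. At a point where it is almost attained, \eqref{aikawa} gives $r^2\delta^{-\alpha-2}\lesssim\delta^{-\alpha}$. So $\delta\gtrsim r$, and \eqref{aikawa} then gives $\int_{B(\xi,r)}d^{-\alpha-2}\lesssim r^\alpha$.

This is Aikawa's condition, and we use its self-improvement (compare \cite{LT}). Let $r\le5$, and let $N_j$ be the cardinality of a maximal $2^{-j}r$-separated subset of $\Lambda\cap B(\xi,r)$. The set $\{d<2^{-j}r\}\cap B(\xi,2r)$ has measure $\gtrsim N_j(2^{-j}r)^n$. Hence $\sum_{j\ge1}N_j2^{-j\alpha}\le C$. Fix an integer $J>\max(2C,1/\alpha)$ and put $s=\alpha-1/J$. Some $j\le J$ has $N_j2^{-j\alpha}\le1/2$, and so $N_j(2^{-j}r)^s\le r^s$.

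Replace $B(\xi,r)$ by these $N_j$ balls, and repeat with every ball of radius larger than $\rho$. We obtain a cover of $\Lambda\cap B(\xi,r)$ by balls with radii $r_i\in[2^{-J}\rho,\rho]$ and $\sum r_i^s\le r^s$. There are at most $2^{Js}(r/\rho)^s$ of them.
\end{proof}

\subsection*{Proof of Theorem \ref{structure}}
Put $f=v^{-1/\alpha}$. The bound on the Schouten tensor of $f^{-2}g_0$ reads
\begin{equation}\label{schouten}
\Big|f\nabla^2f+\tfrac12\big(f^2-|\nabla f|^2\big)g_0\Big|\le K\qquad\text{for }\tau\ll0 .
\end{equation}
At a maximum of $|\nabla f|$ we have $\nabla^2f(\nabla f,\cdot)=0$. Hence
\begin{equation}\label{lip}
\max|\nabla f|^2\le\max f^2+2K .
\end{equation}

We will use one observation twice. There is no point $\xi$ such that all balls whose closure avoids $\xi$ are admissible. Otherwise, with $\xi$ at infinity, all half-spaces would be admissible. The Euclidean conformal factor would then be constant in space, which is impossible for a smooth metric on $\Sn$.

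We first show that $f$ is bounded as $\tau\to-\infty$. Suppose that $M_k=\max f(\cdot,\tau_k)\to\infty$. By \eqref{schouten} and \eqref{lip}, a subsequence of $f(\cdot,\tau_k)/M_k$ converges uniformly, and in $C^1_{loc}$ where the limit is positive. On that set the limit satisfies \eqref{schouten} with $K=0$. Its trace-free Hessian vanishes, so on each component it is the restriction of an affine function. The equation and the normalization force it to be $(1-\xi\cdot x)/2$ for some $\xi\in\Sn$. This is the flat metric on $\Sn\setminus\{\xi\}$, for which every ball whose closure avoids $\xi$ is strict. As in Lemma \ref{reflection}, all these balls are admissible, contrary to the observation.

So $f$ is bounded and uniformly Lipschitz. Also $|\partial_\tau f|\lesssim f$, because $|t|R$ is bounded. Every sequence $\tau_k\to-\infty$ therefore has a subsequence as in (F), and \eqref{standing} holds unless $\Lambda=\emptyset$.

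Suppose that $\Lambda=\emptyset$. The Yamabe energy ${\rm vol}^{-(n-2)/n}\int R$ is scale invariant, and it decreases strictly along the flow unless $R$ is constant in space. It has a finite limit at $-\infty$ and is constant along $v_\infty$. Hence $v_\infty$ is round by Obata's theorem \cite{Ob}. The energy of $g(t)$ is then minimal for all $t$, so $g(t)$ is round. This case was excluded.

The three lemmas now apply. By Lemma \ref{gradient} and \eqref{mass}, $v$ is locally bounded on $\Omega$ as $\tau\to-\infty$. So the set obtained from any other sequence is contained in $\Lambda$. Exchanging the two sequences, we see that it equals $\Lambda$. This proves (1), (3) and the gradient bound. By the observation, $\Lambda$ is not a point.

If a hypersphere contains $\Lambda$, the two balls that it bounds are admissible, so $v=v^B$. This completes (2), and gives rotational symmetry when $\Lambda$ has two points. Conversely, symmetries preserve $\Lambda$. An $O(n)$-invariant set of dimension less than $n-1$ contains only the poles, and (4) follows. \qed

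\section{Eigenfunctions of slow growth}\label{sec:eigen}

From now on $V$ and $h$ are as in Lemma \ref{lower}, and $\Delta=\Delta_h$. By case (S) and elliptic estimates,
\begin{equation}\label{V}
V\approx d^{-\alpha},\qquad|\nabla^k_{g_0}V|\lesssim d^{-\alpha-k},\qquad\dim_A\Lambda<\alpha .
\end{equation}
So $h\approx d^{-2}g_0$ has bounded geometry. Moreover,
\begin{equation}\label{potential}
V=L^{-1}V^p .
\end{equation}
Indeed, cutting off a test function at distance $\rho$ from $\Lambda$ produces an error $\lesssim\int_{d<2\rho}d^{-\alpha-2}$ in the weak form of $LV=V^p$, and this tends to zero.

Fix $o\in\Omega$. For $x\in\Sn$ and $r>0$ with $d(x)\le r\le10$, Lemma \ref{dimension} provides a point $x_r$ with
$$
|x_r-x|\le2r,\qquad d(x_r)\approx r .
$$

\begin{theorem}\label{eigen}
For every $\varepsilon>0$ there are $\sigma\in(0,1)$, $b>0$ and a positive solution of $\Delta\varphi=\sigma\varphi$ on $\Omega$ such that
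\begin{equation}\label{growth}
\Big(\frac r{r'}\Big)^{b}\lesssim\frac{\varphi(x_{r'})}{\varphi(x_r)}\lesssim\Big(\frac r{r'}\Big)^{3\varepsilon}\qquad\text{for }d(x)\le r'\le r\le10 .
\end{equation}
\end{theorem}

The proof takes the rest of the section.

\smallskip
\noindent{\sc Geometry of the domain.}

\begin{lemma}\label{uniform}
If $d(x),d(y)\ge r/K$ and $|x-y|\le Kr$, where $K\ge1$, then ${\rm dist}_h(x,y)\le C(K)$.
\end{lemma}

\begin{proof}
By compactness we may assume that $r$ is small. For small $\eta$, cover $\Lambda\cap B(x,4Kr)$ by $C\eta^{-\alpha}$ balls of radius $\eta r$. Consider the points $z\in B(x,r)$ for which the great arc from $x$ to $z$, or from $y$ to $z$, meets one of the doubled balls. They form a set of measure at most $C\eta^{n-1-\alpha}r^n$. If $\eta=\eta(K)$ is small, some $z$ lies outside this set. Its two arcs stay in $\{d\ge\eta r\}$, so they have bounded $h$-length.
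\end{proof}

Thus $x_r$ and $y_{r'}$ are at bounded distance if $|x-y|\lesssim r\approx r'$, and so are $x$ and $x_{d(x)}$. For $x,y\in\Omega$ put
$$
D(x,y)=|x-y|+d(x)+d(y).
$$
Join $x$ to $y$ by the chain of points $x_r$, with $r$ doubling from $d(x)$ to $D(x,y)$, followed by the points $y_r$, with $r$ halving down to $d(y)$. This gives the upper bound in
$$
1+{\rm dist}_h(x,y)\approx\log\frac{D(x,y)^2}{d(x)d(y)} .
$$
The lower bound holds because $\log d$ and $\log(d(x)+|\cdot-x|)$ are uniformly Lipschitz for $h$. The formula shows that the chains are uniform quasi-geodesics. It also shows that $x\mapsto(1-d(x)/4)x$ embeds $(\Omega,h)$ quasi-isometrically in the Poincar\'e ball. So $(\Omega,h)$ is Gromov hyperbolic, and Theorem \ref{ancona} gives, for each fixed $\sigma>0$,
\begin{equation}\label{mult}
G(x,y)\approx G(x,x_r)\,G(x_r,y)\qquad\text{if }d(x)\le r\lesssim D(x,y).
\end{equation}

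\noindent{\sc Estimates for the Green function.}
In the next two proofs, gradients and integrals refer to $h$. Let $U_\rho$ solve $\Delta U_\rho=\sigma U_\rho$ in $\{d>\rho\}$, with $U_\rho=1$ on $\{d\le\rho\}$. Then $0<U_\rho\le1$, and $U_\rho$ increases with $\rho$.

\begin{lemma}\label{escape}
Given $\varepsilon>0$, there is $\sigma\in(0,1)$ such that $U_\rho\gtrsim(\rho/d)^\varepsilon$ on $\{d\ge\rho\}$, uniformly in $\rho$.
\end{lemma}

\begin{proof}
Constants in this proof do not depend on $\sigma\in(0,1)$ or on the large integer $\ell$. Let $d(x)=r=2^\ell\rho$. For a number $N\ge1$ to be chosen, put
$$
E=1-U_\rho,\qquad\zeta(y)=e^{-|y-x|/(Nr)},
$$
$$
I=\int_{d<4r}|\nabla E|^2\zeta^2,\qquad I'=\int_{r<d<4r}|\nabla E|\,\zeta^2 .
$$
We claim that
\begin{equation}\label{poincare}
\int_{d<2r}E^2\zeta^2\lesssim\ell^2I .
\end{equation}
Cover $\{\rho<d<2r\}$ by balls $B(y,d(y)/2)$ with bounded overlap. From each of them, follow the arc to a nearest point of $\Lambda$ by a chain of $O(\ell)$ overlapping balls of the same form, ending where $E=0$. The weight $\zeta$ varies by a bounded factor along a chain. By Poincar\'e's inequality, the integral of $E^2$ over the first ball is at most $C\ell$ times the integral of $|\nabla E|^2$ over the chain. A given point meets boundedly many chains that start at a given dyadic scale, hence $O(\ell)$ chains in all. This proves \eqref{poincare}.

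On $\{r<d<4r\}$ we have $|\nabla E|\lesssim U_\rho\le1$. Test $-\Delta E=\sigma U_\rho$ with $E\chi\zeta^2$, where $\chi=1$ on $\{d\le r\}$, $\chi=0$ on $\{d\ge2r\}$ and $|\nabla\chi|\lesssim1$. On the support of $\chi$ we have $|\nabla\zeta|\lesssim\zeta/N$. Using \eqref{poincare}, we obtain
$$
I\lesssim\sigma\int_{d>\rho}\zeta^2+I'+\frac\ell N\,I .
$$
Take $N$ to be a large multiple of $\ell$ and absorb the last term. The first integral is $\lesssim(2^\ell N)^n$. If $r<d(y)<4r$, the quasi-geodesic from $x$ to $y$ stays in $\{d\gtrsim r\}$. Harnack's inequality along it gives $U_\rho(y)\lesssim(1+|y-x|/r)^CU_\rho(x)$, so $I'\lesssim\ell^CU_\rho(x)$.

If $U_\rho(x)$ is below a small constant, then $E\ge1/2$ on $B(x,r/2)$, and \eqref{poincare} gives $I\gtrsim\ell^{-2}$. In all cases, therefore,
$$
\ell^{-2}\lesssim\sigma(2^\ell\ell)^n+\ell^CU_\rho(x).
$$
Choose first $\ell$ large and then $\sigma$ small. We get $U_\rho\ge2^{-\varepsilon\ell}$ on $\{d=2^\ell\rho\}$, for every $\rho$. By the maximum principle, $U_\rho\ge2^{-\varepsilon\ell}U_{2^\ell\rho}$ on $\{d\ge2^\ell\rho\}$.

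For a general $x$, take $\rho'=2^{-k\ell}d(x)\in(2^{-\ell}\rho,\rho]$. Iteration gives
$U_\rho(x)\ge U_{\rho'}(x)\ge2^{-\varepsilon k\ell}\ge2^{-\varepsilon\ell}(\rho/d(x))^\varepsilon$.
\end{proof}

We fix this $\sigma$. Constants may now depend on $\varepsilon$ and $\sigma$.

\begin{lemma}\label{sums}
There is $b_0>0$ with the following property. Let $\xi\in\Lambda$, $r\le3$, $q\le1/100$ and $\rho=qr$, and let $\mathcal N$ be a maximal $\rho$-separated subset of $\Lambda$. Then, with constants independent of these choices,
$$
q^{2\varepsilon}\lesssim\sum_{\eta\in\mathcal N\cap B(\xi,r/2)}G(\xi_r,\eta_\rho)\le\sum_{\eta\in\mathcal N}G(\xi_r,\eta_\rho)\lesssim q^{b_0}.
$$
\end{lemma}

\begin{proof}
By \eqref{V}, $\Delta V^\gamma\le\frac\sigma2V^\gamma$ for a small $\gamma>0$. Hence $\int G_\sigma(x,\cdot)V^\gamma\le\frac2\sigma V^\gamma(x)$. The unit $h$-balls about the points $\eta_\rho$ have bounded overlap, so the upper bound follows with $b_0=\alpha\gamma$.

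For the lower bound, multiply $U_\rho$ by a smooth cutoff that vanishes on $\{d\le2\rho\}$ and equals one on $\{d\ge3\rho\}$. The product has compact support. Its image under $\sigma-\Delta$ is bounded and supported in $\{2\rho\le d\le3\rho\}$. Green's formula gives $U_\rho\lesssim\sum_{\mathcal N}G(\cdot,\eta_\rho)$ on $\{d\ge3\rho\}$, and the sum is $\gtrsim1$ where $d\approx\rho$. So Lemma \ref{escape} yields
$$
\sum_{\eta\in\mathcal N}G(\xi_{r'},\eta_\rho)\ge c_0q^\varepsilon\qquad\text{for }\rho\le r'\le r .
$$
By \eqref{mult} and the upper bound, the terms with $\eta\notin B(\xi,r/2)$ add up to at most $C_0G(\xi_{r'},\xi_r)$. We may assume $C_0\ge c_0$. Put $\theta=c_0q^\varepsilon/(2C_0)<1$, and let $r'$ run through $r,r/2,r/4,\dots$ while $r'\ge\rho$.

If $G(\xi_r,\xi_{r'})>\theta$ for all these $r'$, one term with $|\eta-\xi|\le\rho$ already gives $G(\xi_r,\eta_\rho)\gtrsim\theta$. Otherwise stop at the first $r'$ with $G(\xi_r,\xi_{r'})\le\theta$. By Harnack's inequality, $G(\xi_r,\xi_{r'})\approx\theta$. The terms with $\eta\in B(\xi,r/2)$ in the last display add up to at least $c_0q^\varepsilon/2$. We conclude with $G(\xi_r,\eta_\rho)\gtrsim G(\xi_r,\xi_{r'})G(\xi_{r'},\eta_\rho)$.
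\end{proof}

\noindent{\sc Distribution of mass on $\Lambda$.}
Let $r_k=3q^k$, and let $\Lambda_k$ be a maximal $r_k$-separated subset of $\Lambda$. Thus $\Lambda_0$ is one point. To each $\eta\in\Lambda_{k+1}$ assign a nearest point of $\Lambda_k$, its {\sl parent}. The children of $\xi\in\Lambda_k$ lie within $r_k$ of $\xi$ and include $\Lambda_{k+1}\cap B(\xi,r_k/2)$. Put
$$
\omega_k(\xi)=G(o,\xi_{r_k}),\qquad Z_k(\xi)=\sum_{\eta\text{ child of }\xi}\frac{\omega_{k+1}(\eta)}{\omega_k(\xi)} .
$$
By \eqref{mult} and Lemma \ref{sums}, $q^{2\varepsilon}\lesssim Z_k\lesssim q^{b_0}$. We fix $q$ so small that
$$
A^{-1}\le Z_k\le\tfrac12,\qquad A=q^{-3\varepsilon}.
$$
The transfers in the next proof are those of \cite{VK}; see \cite{BG} for two-sided bounds without weights.

\begin{lemma}\label{transfer}
There are functions $F_k:\Lambda_k\to(0,\infty)$ such that
\begin{itemize}
\item[(a)] $F_k(\xi)\le AF_k(\xi')$ if $|\xi-\xi'|\le8r_k$;
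\item[(b)] $2F_k(\xi)\le F_{k+1}(\eta)\le AF_k(\xi)$ if $\eta$ is a child of $\xi$;
\item[(c)] if $\mu_k=\sum_\xi F_k(\xi)\omega_k(\xi)\delta_\xi$, then $\mu_{k+1}$ is obtained by moving the mass of $\mu_k$ a distance at most $2r_k$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $F_0=1$, and suppose that $F_k$ satisfies (a). Start with $F(\eta)=F_k(\xi)/Z_k(\xi)$, where $\xi$ is the parent of $\eta$. This divides the mass of each point among its children, and it satisfies (b). As long as $F$ satisfies (b), we have
\begin{equation}\label{twostep}
F(\eta)<A^2F(\eta'')\qquad\text{if }|\eta-\eta''|\le16r_{k+1},
\end{equation}
because the two parents are within $8r_k$ of each other.

Call an ordered pair $(\eta,\eta')$ {\sl bad} if $|\eta-\eta'|\le8r_{k+1}$ and $F(\eta)>AF(\eta')$. Given a bad pair with parents $\xi,\xi'$, move mass from $\eta$ to $\eta'$ until $F(\eta)=AF(\eta')$. Since $F(\eta')$ has increased and $F(\eta)$ has decreased, the new values satisfy
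$$
F(\eta)\ge2AF_k(\xi')\ge2F_k(\xi),\qquad F(\eta')\le F_k(\xi)\le AF_k(\xi').
$$
So (b) still holds. By \eqref{twostep}, no bad pair now begins with $\eta'$ or ends with $\eta$. Hence one bad pair has disappeared and none has been created.

After finitely many transfers (a) holds, and we set $F_{k+1}=F$. A point that has received mass never gives any away. So the total displacement is at most $r_k+8r_{k+1}\le2r_k$.
\end{proof}

\subsection*{Proof of Theorem \ref{eigen}}
The functions
$$
\varphi_J(x)=\int\frac{G_\sigma(x,\eta_{r_J})}{G_\sigma(o,\eta_{r_J})}\,d\mu_J(\eta)
$$
have the same value at $o$, and their poles leave every compact set as $J\to\infty$. A subsequence converges to a positive solution of $\Delta\varphi=\sigma\varphi$.

Fix $\xi\in\Lambda$. Choose $\xi^i\in\Lambda_i$ with $|\xi^i-\xi|\le r_i$, and put $a_i=F_i(\xi^i)$. For $i\le k$, the ancestor of $\xi^k$ in $\Lambda_i$ lies within $4r_i$ of $\xi^i$. So (a) and (b) give
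\begin{equation}\label{ratios}
A^{-1}2^{k-i}\le a_k/a_i\le A^{k-i+1}.
\end{equation}

We show that $\varphi(x)\approx a_k$ for $x=\xi_{r_k}$. Let $J$ be large and put $r=\max(r_k,|\eta-\xi|)$. Applying \eqref{mult} to the numerator and the denominator, we find that the integrand in $\varphi_J(x)$ is comparable to
$$
G(x,\xi_r)/G(o,\xi_r).
$$
By (c), mass moves at most $3r_i$ after step $i$. The points within $4r_k$ of $\xi$ therefore carry $\mu_J$-mass at least $a_k\omega_k(\xi^k)$, which gives $\varphi_J(x)\gtrsim a_k$. By (a) and (c), the points within $r_i$ of $\xi$ carry mass $\lesssim a_i\omega_i(\xi^i)$. Splitting the integral according to $r_{i+1}<r\le r_i$, we get $\varphi_J(x)\lesssim\sum_{i\le k}a_i\lesssim a_k$.

Now \eqref{growth} follows from \eqref{ratios} and Harnack's inequality, with $b$ defined by $q^{-b}=2$. \qed

\section{Ancient solutions and proof of Theorem \ref{existence}}

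A limit of $g(t)/|t|$ for a type I flow clearly has bounded curvature. We prove the converse.

\smallskip
\noindent{\sc The barriers.}
Put $\lambda=\min(1,p-1)$. For $x\in\Omega$ and $0<\varepsilon<1$ let
$$
\Theta_x(y)=\Big[V(y)^{2/\alpha}\big(|x-y|^2+d(x)^2\big)\Big]^{3\varepsilon}\approx\Big(\frac{D(x,y)}{d(y)}\Big)^{6\varepsilon}.
$$
By \eqref{V}, $|\Delta\Theta_x|\le C\varepsilon\Theta_x$, with $C$ independent of $x$ and $\varepsilon$. Fix $\varepsilon$ with $C\varepsilon\le\lambda/2$, and take $\sigma$ and $\varphi$ from Theorem \ref{eigen}.

By \eqref{growth}, $\varphi\to\infty$ at $\Lambda$. Comparing $\varphi(x)$ and $\varphi(y)$ with $\varphi(x_{D(x,y)})$, we also get $\varphi(y)^2\lesssim\varphi(x)^2\Theta_x(y)$. Since $(\lambda-\Delta)\Theta_x\ge\lambda\Theta_x/2$, the Green potential $\psi=(\lambda-\Delta)^{-1}\varphi^2$ is finite and $\psi\lesssim\varphi^2$. Harnack's inequality gives $\psi\gtrsim\varphi^2$. Set
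$$
\kappa=\frac{p-1+\sigma}p,\qquad\Phi=e^{\kappa\tau}\varphi,\qquad\Psi=e^{2\kappa\tau}\psi,\qquad
\mathcal L=\partial_\tau-1+\frac{1-\Delta}p .
$$
Then $\Psi\approx\Phi^2$, and
\begin{equation}\label{barriers}
\mathcal L\Phi=0,\quad(1-\Delta)\Phi=(1-\sigma)\Phi,\quad p\,\mathcal L\Psi\ge\Phi^2,\quad(1-\Delta)\Psi\ge\Phi^2 .
\end{equation}

\noindent{\sc Approximating flows.}
Let $\tau_j\to-\infty$, and put $Y=(1-\sigma)\Phi(\cdot,\tau_j)$. Start from $Ve^{-Y/p}$ and, inside $\{Y>1\}$, interpolate to a small positive constant near $\Lambda$. This gives a smooth positive function $v(\cdot,\tau_j)$ on $\Sn$ such that $w=1-(v/V)^p$ equals $1-e^{-Y}$ on $\{Y\le1\}$ and lies in $[1/2,1]$ elsewhere. Therefore
\begin{equation}\label{initial}
\theta Y-\theta^2Y^2\le w(\cdot,\tau_j)\le Y\qquad\text{for all }\theta\in[0,1].
\end{equation}
Let $v=v_j$ be the solution of \eqref{fde} with this initial value. By comparison $v\le V$, so $0\le w\le1$. All constants below are independent of $j$. Put
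$$
P=L^{-1}v^p,\qquad W=1-P/V .
$$
By \eqref{potential}, $0<P\le V$. Equation \eqref{fde} becomes
\begin{equation}\label{dual}
\partial_\tau P=P-v .
\end{equation}
Conformal covariance gives $L(V\cdot)=V^p(1-\Delta)$. Hence $(1-\Delta)W=w$ and $\partial_\tau W=W-1+(1-w)^{1/p}$. Since $w/p\le1-(1-w)^{1/p}\le w/p+w^2$ on $[0,1]$, we obtain
\begin{equation}\label{kpp}
-w^2\le\mathcal LW\le0 .
\end{equation}

\begin{lemma}\label{trap}
There is $c_1\in(0,1)$ such that $c_1\min(1,\Phi)\le W\le\Phi$ as long as $v$ exists.
\end{lemma}

\begin{proof}
For $\theta\in(0,1]$ consider
$$
X_1=W-\Phi,\qquad X_2=\theta\Phi-p\theta^2\Psi-W .
$$
Both tend to $-\infty$ at $\Lambda$, locally uniformly in time. At $\tau_j$ they satisfy $(1-\Delta)X_i\le0$, by \eqref{barriers} and \eqref{initial}. So they are nonpositive at that time. Since $\mathcal LX_1\le0$, the function $X_1$ stays nonpositive.

At a positive spatial maximum of $X_2$ we have $(1-\Delta)X_2>0$, and hence $0\le w\le\theta\Phi$. At such a point \eqref{kpp} gives $\mathcal LX_2\le-\theta^2\Phi^2+w^2\le0$, so $\partial_\tau X_2\le X_2$. Thus $X_2$ also stays nonpositive.

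We have shown that $W\ge\theta\Phi-C\theta^2\Phi^2$ for every $\theta\in(0,1]$. At each point choose $\theta=\min(1,1/(2C\Phi))$.
\end{proof}

In particular $P(o,\tau)\ge V(o)/2$ as long as $\Phi(o,\tau)\le1/2$. So $v$ cannot become extinct before $\tau_*+2$, where $\tau_*$ is a fixed and sufficiently negative time.

\smallskip
\noindent{\sc Two-sided bounds.}
For $x\in\Sn$ and $\tau\le\tau_*$, let $\rho=\rho(x,\tau)$ be the smallest power of two in $[d(x),4]$ with $\Phi(x_\rho,\tau)\le1$. By \eqref{growth} it exists, and $\rho\gtrsim e^{\kappa\tau/b}$. By minimality,
\begin{equation}\label{cases}
\text{either}\quad\rho<2d(x)\quad\text{or}\quad\Phi(x_\rho,\tau)\approx1 .
\end{equation}
Put $Q(x,\tau)=B(x,\rho/4)\times[\tau-1,\tau]$.

\begin{lemma}\label{upper}
There is $T_0$ such that $v\lesssim\rho^{-\alpha}$ on $Q(x,\tau)$ whenever $\tau_j+T_0+3\le\tau\le\tau_*$.
\end{lemma}

\begin{proof}
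In the first case of \eqref{cases} this follows from $v\le V$. We consider the second case. The solution of
$$
\beta'=\beta-\beta^{1/p},\qquad\beta(0)=1-c_1,
$$
reaches zero at a finite time $T_0$. Put $\tau'=\tau-T_0-2$. On $B(x,\rho)$ we have $\Phi(\cdot,\tau')\gtrsim(\rho/d)^b$ by \eqref{growth}. So at each point of this ball either $\Phi(\cdot,\tau')\ge1$ or $d\gtrsim\rho$. Lemma \ref{trap} then gives
$$
P(\cdot,\tau')\le(1-c_1)V+C\rho^{-\alpha}\quad\text{on }B(x,\rho).
$$

Take a smooth cutoff $\chi$ that vanishes on $B(x,\rho/2)$ and equals one outside $B(x,3\rho/4)$. Compare the kernel of $L^{-1}$ with the kernel based at $x_\rho$, and use \eqref{potential}. This shows that $L^{-1}(\chi V^p)$ on $B(x,\rho/4)$, and $L^{-1}((1-\chi)V^p)$ outside $B(x,\rho)$, are both $\lesssim V(x_\rho)\approx\rho^{-\alpha}$. Recall also that $P\le V$. For a large $C$, the function $H=C\rho^{-\alpha}+L^{-1}(\chi V^p)$ therefore satisfies
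$$
LH\ge0,\qquad P(\cdot,\tau')\le(1-c_1)V+H\ \text{ on }\Omega,\qquad H\lesssim\rho^{-\alpha}\ \text{ on }B(x,\rho/4).
$$

For $0\le s<T_0$, the function $X=P(\cdot,\tau'+s)-\beta(s)V-e^sH$ tends to $-\infty$ at $\Lambda$. At a positive spatial maximum we have $LX>0$, so $v^p>\beta V^p$. There \eqref{dual} gives
$$
\partial_sX=X-(v-\beta^{1/p}V)\le X .
$$
Hence $X\le0$. Letting $s\to T_0$, we find $P(\cdot,\tau-2)\lesssim\rho^{-\alpha}$ on $B(x,\rho/4)$.

By \eqref{dual} and $P>0$, the integral $\int_{\tau-2}^{\tau-1}v$ obeys the same bound. The lemma now follows from \eqref{onesided}.
\end{proof}

For a lower bound, integrate \eqref{dual} and use \eqref{onesided}:
$$
P(\tau)=\int_0^2e^{-s}v(\tau+s)\,ds+e^{-2}P(\tau+2)\le Cv(\tau)+e^{-2}V .
$$
Together with $W\le\Phi$, this shows that for $\tau_j+1\le\tau\le\tau_*$
\begin{equation}\label{core}
v\gtrsim V\quad\text{wherever }\Phi\le1/2 .
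\end{equation}

\subsection*{Proof of Theorem \ref{existence}}
Fix a compact interval of $(-\infty,\tau_*]$. For large $j$, Lemma \ref{upper} bounds the $v_j$ uniformly on $\Sn$ during this interval. By \eqref{onesided} they satisfy $(L+C)v_j\ge0$ there, and by \eqref{core} they are bounded below near $o$. Hence they are bounded below on all of $\Sn$. A subsequence converges smoothly to a positive ancient solution $v\le V$ on $\Sn$. It inherits Lemmas \ref{trap} and \ref{upper} and the bound \eqref{core}, and it satisfies $Lv\ge0$.

Let $\rho=\rho(x,\tau)$ and $r=\min(K\rho,4)$, with $K$ a large constant. By \eqref{growth}, and after decreasing $\tau_*$, we have $\Phi\le1/2$ on $B(x_r,d(x_r)/2)$ up to time $\tau$. So $v\gtrsim\rho^{-\alpha}$ on a ball of radius $\approx\rho$ at distance $\lesssim\rho$ from $x$. Since $Lv\ge0$, comparison with a multiple of $|\cdot-x_r|^{2-n}$ extends this bound to $B(x,\rho/4)$. We conclude that
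$$
v\approx\rho^{-\alpha}\quad\text{on }Q(x,\tau),\qquad\text{for all }x\in\Sn\text{ and }\tau\le\tau_* .
$$

Dilate space by $1/\rho$ and multiply $v$ by $\rho^\alpha$. This changes neither the evolving metric nor the form of \eqref{fde}. We obtain a solution between two fixed positive constants on a cylinder of fixed size. Interior estimates bound the curvature of $v^{4/(n-2)}g_0$ at $(x,\tau)$, uniformly in $x$ and $\tau$. Thus the flow is of type I.

Finally, $0\le L^{-1}(V^p-v^p)(o)\le V(o)\Phi(o,\tau)$. Hence $v^p\to V^p$ in $L^1(\Sn)$ as $\tau\to-\infty$. By \eqref{core} and interior estimates, the convergence is smooth on compact subsets of $\Omega$. Since $V$ is finite on $\Omega$ and tends to infinity at every point of $\Lambda$, part (1) of Theorem \ref{structure} identifies $\Lambda$ as the limit set of any type I flow with this limit. \qed

\subsection*{Proof of Corollary \ref{examples}}
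(1) By Schoen \cite{Sc1}, the complement of any finite set with at least two points carries a complete conformal metric of constant positive scalar curvature. Its conformal factor is $\approx d^{-\alpha}$ by \cite{CGS}. So its curvature is bounded, and Theorem \ref{existence} applies.

Symmetries preserve the limit set, so it remains to find a finite set with trivial M\"obius stabilizer. Take a set $S$ of $n+3$ points, no $n+2$ of them on a hypersphere. Only finitely many M\"obius maps $\gamma\ne{\rm id}$ send at least $n+2$ points of $S$ into $S$. Choose $x\notin S$ with $\gamma(x)\notin S\cup\{x\}$ for all of them. Then $S\cup\{x\}$ has trivial stabilizer.

(2) By \cite{SY}, the developing map embeds the universal cover conformally as a domain of $\Sn$. The domain is proper because the cover is not compact. The lifted metric is complete and has bounded curvature.

(3) Necessity follows from Theorem \ref{structure}, and $\delta=0$ occurs by (1). For $0<\epsilon\le1/4$, consider the spheres of radius $\epsilon$ centred at the points of $\{1,\dots,N\}^n\subset\RR^n$. Let $\Gamma_\epsilon$ be the Schottky group of even words in the inversions in these spheres. The Hausdorff and Assouad dimensions of its limit set both equal its critical exponent $\delta(\epsilon)$, since that set is Ahlfors regular \cite{Su}.

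On the ball centred at $i$, the inversion centred at $j\ne i$ has derivative $\approx\epsilon^2|i-j|^{-2}$. By Bowen's formula \cite{Bo}, $\delta(\epsilon)$ is continuous and tends to zero with $\epsilon$. Also $\delta(1/4)\ge\alpha$ for large $N$, because $\min_i\sum_{j\ne i}|i-j|^{-2\alpha}\to\infty$ as $N\to\infty$. So every $\delta\in(0,\alpha)$ equals some $\delta(\epsilon)$.

For this $\epsilon$, the series $\sum_{\gamma\in\Gamma_\epsilon}|\gamma'|^\alpha$ of spherical derivatives converges on the domain of discontinuity $\Omega$. Each term has positive image under $L$. The sum therefore defines a metric of positive scalar curvature on the closed manifold $\Omega/\Gamma_\epsilon$. By \cite{Ye} it is conformal to a metric of scalar curvature one. We lift that metric to $\Omega$ and apply Theorem \ref{existence}. \qed

\end{document}
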